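\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\arsinh}{arsinh}

\title{One can hear the shape of a Kleinian drum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the limit set of a convex co-compact Fuchsian group of the second kind is determined, among such sets and up to isometry, by the lengths of its gaps. Likewise, a convex co-compact Kleinian limit set bounded by round circles is determined by their radii. Kac's problem thus has a positive answer for these fractal drums. For spherical radii we obtain the same result in every dimension. The proof expands the functional equation of the scattering operator at the points where this operator degenerates to a differential operator.
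\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda\subset\rr^n$ be compact and let $\Omega$ be the union of the bounded components of $\rr^n\setminus\Lambda$. Kac's problem for \emph{fractal drums} (see \cite{La,LvF}) asks how much of $\Lambda$ can be recovered from the Dirichlet eigenvalues of $\Omega$. Suppose that the components of $\Omega$ are balls, of radii $r_1\geq r_2\geq\dots$ The first eigenvalue gives $r_1$, and after removing the spectrum of this ball one can iterate. The spectrum is therefore equivalent to the list of radii, or to the geometric zeta function
\[\zeta_\Lambda(\la)=\sum_j r_j^\la .\]
This list seems to say nothing about the positions of the balls. Indeed, permuting the first-generation pieces of a self-similar Cantor set does not change its gap lengths, and there are even connected isospectral fractal drums \cite{SC}. We show that limit sets behave differently.

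By a \emph{Kleinian packing} of $S^n=\rr^n\cup\{\infty\}$ we mean a family of at least three open round balls, with disjoint closures, whose union is the domain of discontinuity of a convex co-compact group of M\"obius transformations. The complement $\Lambda$ of this union is its limit set. For $n=1$ we get the limit sets of all non-elementary convex co-compact Fuchsian groups of the second kind. For $n=2$ we get the round Sierpi\'nski carpets of compact hyperbolic $3$-orbifolds with totally geodesic boundary.

\begin{theo}\label{eucl}
Let $n=1$ or $2$, and let $\Lambda_1,\Lambda_2\subset\rr^n$ be limit sets of Kleinian packings. If the bounded components of their complements have the same radii, counted with multiplicity, then a Euclidean isometry maps $\Lambda_1$ to $\Lambda_2$. Equivalently, isospectral drums in this class are congruent.
\end{theo}

The groups are not assumed to be isomorphic or generic, and the radii are not marked. It was known that the radii determine the Hausdorff dimension of $\Lambda$ (Parker \cite{Pa}). Their counting function has a precise asymptotic, by the renewal theory of Lalley \cite{Lal} and the work of Kontorovich--Oh \cite{KO} and Oh--Shah \cite{OS}. The closest uniqueness result that we know of is due to Cornelissen and Marcolli \cite{CM}, who recover a Riemann surface from an infinite, marked family of zeta functions on a Schottky limit set. For a related unmarked invariant, the orthospectrum of a surface, Masai and McShane \cite{MM} proved a finiteness theorem.

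If the radii are measured on the round sphere, there is no restriction on the dimension.

\begin{theo}\label{sph}
Let $n\geq1$. Two Kleinian packings of $S^n$ by caps of radius less than $\pi/2$ which have the same spherical radii, counted with multiplicity, are congruent under $O(n+1)$.
\end{theo}

The positions of the balls are read from the analytic continuation of $\zeta_\Lambda$. Up to explicit terms, $\zeta_\Lambda(n/2+\nu)$ is the value at one point of $S(\nu)1$, where $S(\nu)$ is the scattering operator of the quotient of $\hh^{n+1}$. At positive integers $S(\nu)$ has poles whose residues are differential operators, by Graham--Zworski \cite{GZ}. Near these points $S(-\nu)=S(\nu)^{-1}$ is a power series in $\sin\pi\nu$. Expanding $S$ at a degenerate value, on the kernel of the resulting boundary operator, and then applying a functional equation is a technique of Guillarmou and Guillop\'e \cite{GG}. We apply it at all large integers, so that Carlson's theorem separates the powers of $\sin\pi\nu$. The first order term is a sum over \emph{pairs} of balls. We extract their relative positions from it, and repeat until the whole packing is recovered.

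\medskip
\textsl{Remark 1:} The limit set determines the group up to commensurability. Nothing more can be expected, since subgroups of finite index have the same limit set.

\medskip
\textsl{Remark 2:} We do not treat packings with tangent balls, such as Apollonian ones. Nor do we prove Theorem \ref{eucl} for $n\geq3$.

\section{The scattering operator of a packing}

We use the hyperboloid model $\hh^{n+1}\subset\rr^{n+1,1}$ and view a packing $\mc{C}$ as the set of hyperplanes $C$ spanned by its spheres. Let $v_C$ be the unit normal of $C$ pointing away from the ball. Then $\ip{v_C,v_{C'}}=-\cosh d(C,C')$ for $C\ne C'$, and the convex hull of $\Lambda$ is $N=\{z:\ip{z,v_C}\geq0\text{ for all }C\}$. We write $\pi_C$ for the orthogonal projection to $C$ of a point or an ideal point, and $\pi_CC'$ for the foot on $C$ of the common perpendicular.

Let $G$ be the group of \emph{all} isometries preserving $\mc{C}$. It is discrete, because the $v_C$ form a discrete spanning set, and it acts cocompactly on $N$. We use the following standard consequences. There are finitely many orbits of pairs $(C,C')$ at bounded distance. The set $\Lambda$ has measure zero, every orbit in $\mc{C}$ accumulates on all of $\Lambda$, and the pairs of fixed points of loxodromic elements are dense in $\Lambda\times\Lambda$. Moreover
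\begin{equation}\label{thick}
\text{a non-zero analytic function cannot vanish on a non-empty open subset of }\Lambda,
\end{equation}
since such a subset contains infinitely many spheres $\partial C$ within a compact set.

Let $Y=G\backslash\bigsqcup_CC$, a closed hyperbolic $n$-orbifold. Functions on $Y$ are invariant functions on $\bigsqcup_C C$, and orbits are always counted with the inverse of the order of their stabilizer. When several packings $\mc{C}_i$ are considered, $Y$ is the disjoint union of the $Y_i$ and all operators are direct sums. Write
\[\Delta_Y=(n-1)^2/4+k^2,\qquad k\in[0,\infty)\cup i(0,(n-1)/2].\]
All but finitely many values of $k$ are real and positive, which we indicate by $k>0$. Let $E_k$ be the spectral projectors. The letter $\varphi$ denotes an element of a real orthonormal eigenbasis, with parameter $k$. The multiplicities and the sup norms grow polynomially in $k$.

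For $y\in C$, the null vector $\xi_y=y-v_C$ represents the end, in the ball, of the normal ray at $y$. Put
\[\rho_\beta(t)=\log\frac{\cosh t+\beta}{1+\beta}.\]
Let $p\in C$ and $t=d(y,p)$. If $z=p\cosh r+v_C\sinh r$, and if $C'$ is at distance $d$ from $C$ with $\pi_CC'=p$, then
\begin{equation}\label{dist}
-\ip{z,\xi_y}=e^{r+\rho_{\tanh r}(t)},\qquad \ip{\xi_y,v_{C'}}=e^{d+\rho_{\coth d}(t)}.
\end{equation}
In coordinates where $\xi_y=\infty$ and $\partial C$ is the unit sphere, $\ip{\xi_y,v_{C'}}^{-1}$ is the Euclidean radius of $\partial C'$. In particular $\sum_{C'\neq C}\ip{\xi_y,v_{C'}}^{-n}=1$.

Throughout, $\la=n/2+\nu$, $F$ is the hypergeometric function, and
\[c(\nu)=\frac{\Gamma(\la)}{(4\pi)^{n/2}\Gamma(\nu)},\qquad
a(\nu,k)=\frac{\Gamma(\nu)\Gamma(\nu+1)}{\Gamma(\nu+\frac12+ik)\Gamma(\nu+\frac12-ik)}.\]
Functions of $k$, such as $a$, are also regarded as operators on $Y$. For $\Re\nu>n/2$ the Poisson operator is
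\[P(\nu)f(z)=c(\nu)\sum_C\int_C(-\ip{z,\xi_y})^{-\la}f(y)\,dy .\]
For $\nu\notin\mathbb{Z}$ the scattering operator is defined by the expansion, as $r\to-\infty$,
\[P(\nu)f(p\cosh r+v_C\sinh r)\sim e^{(n-\la)r}\big(f(p)+\dots\big)+e^{\la r}\big(S(\nu)f(p)+\dots\big),\]
where the dots are series in $e^{2r}$. We need one result from scattering theory \cite{BO,PP,GZ}: on $C^\infty(Y)$ both families extend meromorphically to $\nu\in\cc$, and
\begin{equation}\label{fe}
S(\nu)S(-\nu)=1,\qquad P(-\nu)=P(\nu)S(-\nu).
\end{equation}
For orbifolds, apply this to a torsion-free normal subgroup of finite index and take invariants.

\begin{lem}\label{radial}
Let $\varphi$ be a bounded eigenfunction on $\hh^n$ with parameter $k$. For $\beta>-1$ and $\Re\nu>n/2$,
\[c\,a\int_{\hh^n}e^{-\la\rho_\beta(d(y,p))}\varphi(y)\,dy=
\Big(\frac{1+\beta}{2}\Big)^{n/2}F\Big(\tfrac12+ik,\tfrac12-ik;1+\nu;\frac{1-\beta}{2}\Big)\varphi(p).\]
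\end{lem}
\begin{proof}
By analyticity we may take $\beta=\tanh r$. The kernel is radial, so the contribution of one hyperplane to $P(\nu)\varphi$ has the form $(2\cosh r)^{-n/2}w(r)\varphi(p)$. The eigenvalue equation in $\hh^{n+1}$ reads
\[w''=\big(\nu^2+(k^2+\tfrac14)\cosh^{-2}r\big)w .\]
Moreover $w$ decays at $+\infty$, and the choice of $c$ gives $w\sim e^{-\nu r}$ at $-\infty$. The decaying solution $e^{-\nu r}F(\frac12+ik,\frac12-ik;1+\nu;(1+e^{2r})^{-1})$ behaves at $-\infty$ like
\begin{equation}\label{conn}
a\,e^{-\nu r}(1+\dots)-\frac{\cosh\pi k}{\sin\pi\nu}\,e^{\nu r}(1+\dots),
\end{equation}
by Gauss' connection formula. Hence it equals $aw$.
\end{proof}

Separating the hyperplane through $y$ from the others, we obtain from \eqref{conn}
\begin{equation}\label{split}
S(\nu)=K(\nu)-\frac{D(\nu)}{\sin\pi\nu},\qquad D=\frac{\cosh\pi k}{a(\nu,k)},\qquad K=\sum_{d>0}K_d,
\end{equation}
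where $K_d$ is the symmetric smoothing operator
\[K_df(y)=c\sum_{d(C,C')=d}\int_{C'}\big(-\tfrac12\ip{\xi_y,\xi_{y'}}\big)^{-\la}f(y')\,dy',\qquad y\in C.\]
Here and below the pairing $\ip{\cdot,\cdot}$ of functions on $Y$ is bilinear. Lemma \ref{radial} with $\beta=1$ shows that, for a finite sum $h$ of eigenfunctions, $K_d\,ah=e^{-\la d}X_dh$ with
\begin{equation}\label{Xd}
X_dh(y)=\sum_{d(C,C')=d}e^{-\la\rho_{\coth d}(d(y,\pi_CC'))}\,h(\pi_{C'}\xi_y).
\end{equation}
We put $X=Ka=\sum_de^{-\la d}X_d$. Similarly, given points $z_i$ in the interiors of the hulls $N_i$, we have $\sum_iP(\nu)f(z_i)=c\ip{X^\bullet,f}$. Here $X^\bullet=\sum_{r>0}e^{-\la r}X^\bullet_r$, and for $y\in C\in\mc{C}_i$,
\begin{equation}\label{Xr}
X_r^\bullet(y)=\sum_{\gamma\in G_i:\ \ip{\gamma z_i,v_C}=\sinh r}e^{-\la\rho_{\tanh r}(d(y,\pi_C\gamma z_i))}.
\end{equation}

Let $\mc{Z}=\ker\cosh\pi k$, a finite-dimensional space, with projector $\Pi$. The locally constant functions lie in $\mc{Z}$ if $n$ is even and in $\mc{Z}^\perp$ if $n$ is odd. Let $\mc{Z}^+$ be the space spanned by them and $\mc{Z}$. Define $B=D^{-1}$ on $\mc{Z}^\perp$ and $B=0$ on $\mc{Z}$. On the Sobolev space $\mc{H}=H^n(Y)\subset C^0(Y)$ we have, for $\Re\nu\geq n$,
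\begin{equation}\label{bounds}
\|B\|=O(|\nu|),\qquad \Big\|\sum_{d\geq R}K_d\Big\|=O\big(|\nu|^{M}e^{-R\Re\nu}\big)
\end{equation}
for some $M$ and every $R$. Indeed, for real $k$ the operator $B$ is $\frac\nu\pi\mathrm{B}(\nu,\frac12+ik)\mathrm{B}(\nu,\frac12-ik)$ in terms of Euler's beta function, and Stirling's formula handles the other $k$. The second bound follows from Schur's test at $\la=n$. One uses that $-\frac12\ip{\xi_y,\xi_{y'}}\geq e^d$, and that the logarithm of this function has bounded derivatives in $y$. The tails of $X^\bullet$ satisfy the same estimate, because $\sum_\gamma(-\ip{\gamma z_i,\xi_y})^{-n}$ is bounded on $Y$.

By a \emph{series} we shall mean a sum $\sum_\tau e^{-\la\tau}\Phi_\tau(\nu)$ over a discrete subset of $[0,\infty)$, absolutely convergent for large real $\nu$, whose terms with $\tau\geq R$ add up to $O(\nu^Me^{-R\nu})$. Thus $X^\bullet$ and $Xh$, for $h\in\mc{Z}^+$, are series, and products of series are series.

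\section{Expansion of the functional equation at the integers}

Set $\eps=\sin\pi\nu$. Let $W=c\,\Pi aX|_{\mc{Z}}=c\,a\Pi K\Pi a$ and $\delta(\nu)=\det W$, with $\delta=1$ if $\mc{Z}=0$.

\begin{lem}
The function $\delta$ is not identically zero.
\end{lem}
\begin{proof}
Since $\Pi K\Pi=\Pi S\Pi$ is meromorphic on $\cc$, it suffices to show that $\Pi S(-\nu)$ is injective on $\mc{Z}$ for generic large real $\nu$. Suppose that $h\in\mc{Z}$ and $f=S(-\nu)h\in\mc{Z}^\perp$. Then $(D-\eps K)f=-\eps h$, and applying $B$ gives $f=\eps BKf$. As $\|BK\|<1$ by \eqref{bounds}, we get $f=0$ and $h=0$.
\end{proof}

The operator $A=1-\Pi+\Pi K$ is therefore invertible wherever $\delta\ne0$, and
\begin{equation}\label{Ainv}
A^{-1}f=f-c\,aW^{-1}a\Pi Kf\quad(f\in\mc{Z}^\perp),\qquad A^{-1}f=c\,aW^{-1}af\quad(f\in\mc{Z}).
\end{equation}
For a locally constant function $h\neq0$ define a non-zero $\mc{Z}^+$-valued series by
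\[g^\circ=\adj(W)h\quad(n\text{ even}),\qquad g^\circ=\delta h-\adj(W)\,c\,\Pi aXh\quad(n\text{ odd}).\]
By \eqref{Ainv}, $A^{-1}h$ is a non-zero scalar multiple of $ag^\circ$.

\begin{prop}\label{carlson}
Let $\ell_\nu$ be a holomorphic, polynomially bounded family of linear forms on $\mc{H}$, for $\Re\nu\geq n$. If $\ell_\nu(S(-\nu)h)=0$ identically, then
\[\ell_\nu(ag^\circ)=0\qquad\text{and}\qquad \ell_\nu(A^{-1}BXg^\circ)=0 .\]
\end{prop}
\begin{proof}
The function $f=S(-\nu)h$ solves $(D-\eps K)f=-\eps h$. Applying $B-\eps^{-1}\Pi$ gives
\[(A-\eps BK)f=\Pi h-\eps Bh,\]
and the right hand side is a non-zero multiple of $h$. Hence, near any large integer where $\delta\neq0$,
\[\sum_{j\geq0}(\sin\pi\nu)^jT_j(\nu)=0,\qquad T_j=\ell_\nu\big((A^{-1}BK)^jA^{-1}h\big).\]
Suppose that $T_0,\dots,T_{j-1}$ vanish identically. Then $T_j$ vanishes at these integers, so $\delta^{j+2}T_j$ vanishes at all large integers. This function is holomorphic and polynomially bounded in a half-plane, by \eqref{bounds}, so it is zero by Carlson's theorem. The cases $j=0,1$ are the claim.
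\end{proof}

\section{From single balls to pairs of balls}

The aim of this section is the following statement.

\begin{prop}\label{key}
Let $\mc{C}_i$ be finitely many Kleinian packings, let $z_i$ be an interior point of $N_i$, and let $h\neq0$ be locally constant on $Y$. Suppose that, as measures on $\rr$,
\[\sum_i\sum_{C\in\mc{C}_i}h(C)\,\delta_{\ip{z_i,v_C}}=0.\]
Then there is an analytic function $g_*\neq0$ on $Y$ such that, as measures on $\rr^3$,
\[\sum_i\sum_{C\neq C'\in\mc{C}_i}g_*(\pi_{C'}z_i)\,\delta_{(\ip{z_i,v_C},\ip{z_i,v_{C'}},\ip{v_C,v_{C'}})}=0 .\]
\end{prop}

We need two algebras of functions of $\nu$. Let $\mc{L}$ consist of the functions $\nu^M\int_0^\infty e^{-\nu s}\alpha(\sqrt s)\,ds$, where $M\in\mathbb{N}$, $\alpha$ is real analytic on $[0,\infty)$, and $\alpha(\sqrt s)$ grows at most exponentially in $s$. The substitution $s'=s\sin^2\theta$ in a convolution shows that $\mc{L}$ is an algebra. By Watson's lemma, an element of $\mc{L}$ which is $O(\nu^{-\infty})$ on the positive axis is zero.

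Let $\mc{F}$ be the algebra generated by the rational functions with real poles and by the functions
\begin{equation}\label{J}
J(\nu)=\frac1{\mathrm{B}(\nu+b,b')}\int_0^1u^{\nu+b-1}(1-u)^{b'-1}\Theta(u)\,du=\sum_{j\geq0}\theta_j\frac{(\nu+b)_j}{(\nu+b+b')_j}.
\end{equation}
Here $b\in\rr$, $b'\in\{1,n/2\}$, and $\Theta=\sum\theta_ju^j$ is holomorphic near the closed unit disc.

\begin{lem}\label{classF}
We have $\mc{F}\subset\mc{L}$. A non-zero $\Phi\in\mc{F}$ is meromorphic on $\cc$ with real poles. It is asymptotic to a non-zero multiple of a power of $\nu$ along the positive axis and along every non-real horizontal line.
\end{lem}
\begin{proof}
Put $u=e^{-s}$. The inclusion follows, because $1/\mathrm{B}(x,b')$ is a multiple of $(x)_M\mathrm{B}(x+b',M-b')$ for a large integer $M$. On the lines in question $(x)_j/(x+b')_j$ is bounded by a fixed power of $1+j$. It is also holomorphic in $1/x$ and uniformly bounded for $|x|\geq2(j+b')$. Since $\theta_j$ decays geometrically, $J$ has one and the same expansion in powers of $1/\nu$ along all these lines, and hence so does $\Phi$. This expansion is not zero, as $\Phi\in\mc{L}$.
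\end{proof}

Call $X_dh$, for an eigenfunction $h\in\mc{Z}^+$, a \emph{plane term}, and call $X_r^\bullet$ a \emph{point term}. For either kind of term $U$ put $[U,\varphi]=c\,a(\nu,k)\ip{U,\varphi}$. The next lemma is a computation, carried out in the Appendix.

\begin{lem}\label{coef}
The function $[U,\varphi]$ is the product of a rational function with real poles and a function \eqref{J}, in which only $\Theta$ depends on $\varphi$. For each $\eta>0$ there is a complex neighbourhood of $[0,1]$ on which $\Theta=O(e^{\eta|k|})$ for a plane term, and $\Theta=O(e^{(\pi/2+\eta)|k|})$ for a point term.
\end{lem}

In particular $W$, $\delta$ and $g^\circ$ are series with coefficients in $\mc{F}$. We call \emph{correlation} a finite sum
\[Q(T)=\sum\Phi(\nu)\ip{U,TU'},\]
where $\Phi\in\mc{F}$, $U'$ is a plane term, $U$ is a term of either kind, and the argument $T$ is a function of $k$. We first separate the frequencies.

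\begin{lem}\label{freq}
Let $Q_\tau$ be correlations, and let $\Xi_\tau\in\mc{L}$ be meromorphic on $\cc$ with real poles. Suppose that $\sum_\tau e^{-\la\tau}(c^2Q_\tau(B)+\Xi_\tau)$ is a series with sum zero. Then each of its terms vanishes, and $Q_\tau(E_k)=0$ for all $\tau$ and all $k>0$.
\end{lem}
\begin{proof}
We have
\begin{equation}\label{ksum}
c^2\ip{U,BU'}=\nu\sum_{\varphi\perp\mc{Z}}\frac{\Upsilon(\nu,k)}{\cosh\pi k}\,[U,\varphi]\,[U',\varphi],
\end{equation}
where, with $\mathsf{P}$ the Legendre function,
\begin{equation}\label{ups}
\Upsilon(\nu,k)=\frac{\Gamma(\nu+\frac12+ik)\Gamma(\nu+\frac12-ik)}{\Gamma(\nu+1)^2}=\int_0^\infty e^{-\nu s}\,\mathsf{P}_{ik-1/2}(2e^s-1)\,ds .
\end{equation}
Laplace's integral
\begin{equation}\label{lap}
\mathsf{P}_{ik-1/2}(x)=\frac1\pi\int_0^\pi\big(x+\sqrt{x^2-1}\cos\theta\big)^{ik-1/2}d\theta,\qquad\Re x>0,
\end{equation}
shows that $\mathsf{P}_{ik-1/2}(2e^s-1)=O(e^{\eta|k|})$ in a complex neighbourhood of any interval $[0,s_0]$. For $s\geq0$ and real $k$ this function is bounded by $1$.

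Up to a fixed factor in $\mc{L}$, each term of \eqref{ksum} is thus the Laplace transform of a convolution of three functions. This convolution is a fixed power of $\sqrt s$ times a function which is holomorphic near $[0,s_0]$ and $O(e^{(\pi/2+3\eta)|k|})$ there. On $[0,\infty)$ the same bound holds up to a fixed exponential in $s$. Since we divide by $\cosh\pi k$, the sum converges and belongs to $\mc{L}$. Now the first non-zero coefficient of our series would be exponentially small on the positive axis, which is impossible in $\mc{L}$. So all coefficients vanish.

Taylor's formula at $u=0$ continues \eqref{J} to $\cc$ with the same bound in $k$ as $\Theta$, locally uniformly away from the poles. Hence \eqref{ksum} converges on $\cc$ to a meromorphic function. For $k>0$, only the terms with this $k$ can have a pole at $\nu_j=-\frac12-ik-j$, $j\in\mathbb{N}$. The residues vanish, so
\[c^2a^2Q_\tau(E_k)=\sum\Phi\sum_{\varphi=E_k\varphi}[U,\varphi][U',\varphi]\in\mc{F}\]
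vanishes at every $\nu_j$. By Lemma \ref{classF} it is zero.
\end{proof}

Next we separate the distances. By \eqref{Xd} and \eqref{Xr}, a term is a sum of \emph{bumps} $H(y)e^{-\la\rho_\beta(d(y,p))}$, with $\beta>0$ and $H$ smooth and bounded. Let $M_t$ be the operator of averaging over spheres of radius $t$, which is a function of $k$. Unfolding writes $Q(M_t)$ as a sum, over orbits of pairs of bumps on the same hyperplane, of integrals
\begin{equation}\label{unfold}
\Phi(\nu)\int_{d(y,y')=t}H(y)H'(y')\,e^{-\la\left(\rho_\beta(d(y,p))+\rho_{\beta'}(d(y',p'))\right)}\,dm(y,y'),
\end{equation}
where $m$ is an invariant measure. The \emph{type} of the pair is $(\{\beta,\beta'\},t_0)$, with $t_0=d(p,p')$. There are finitely many orbits with $t_0$ bounded. Put
\[R_{\beta,\beta'}(x)=\min\{\rho_\beta(u)+\rho_{\beta'}(u'):u+u'=x\}.\]

\begin{lem}\label{types}
Suppose that $Q(E_k)=0$ for all $k>0$. Then for $t>0$ outside a countable set, the integrals \eqref{unfold} of any one type add up to $O(\nu^{-\infty}e^{-\nu R_{\beta,\beta'}(t-t_0)})$ as $\nu\to+\infty$.
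\end{lem}
\begin{proof}
The derivative $\dot\rho_\beta$ is an increasing bijection $\rr\to(-1,1)$, with inverse
\[u_\beta(\mu)=\theta+\arsinh(\beta\sinh\theta),\qquad\mu=\tanh\theta .\]
So $R_{\beta,\beta'}$ is even, analytic, strictly convex and proper, and the inverse of its derivative is $u_\beta+u_{\beta'}$. The Taylor expansion of this inverse gives $\beta+\beta'$ and $\beta^3+\beta'^3$, hence $\{\beta,\beta'\}$. The analytic function $t\mapsto R_{\beta,\beta'}(t\pm t_0)$ therefore determines the type. We choose $t$ different from all $t_0$, and such that functions of different types take different values at $t$.

By Lagrange's rule, at a critical point of the phase in \eqref{unfold} the points $y,y',p,p'$ lie on one geodesic. Orienting it from $y$ to $y'$, we have for some $\mu$
\begin{equation}\label{crit}
y=p+u_\beta(\mu),\qquad y'=p'-u_{\beta'}(\mu),\qquad t=\pm t_0-u_\beta(\mu)-u_{\beta'}(\mu).
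\end{equation}
The only critical values are thus $R_{\beta,\beta'}(t\mp t_0)$, and the minimum is $s_*=R_{\beta,\beta'}(t-t_0)>0$. The phase is proper and $\Phi\in\mc{L}$. So \eqref{unfold} is the Laplace transform of a distribution supported in $[s_*,\infty)$ and smooth off these two values. The sum of all these distributions is locally finite.

By hypothesis $Q(M_t)$ is a finite combination of the remaining $Q(E_k)$, which belong to $\mc{L}$ since $1/c$ and $1/a$ do. Its inverse Laplace transform is therefore smooth on $(0,\infty)$. The contributions of all other types are smooth near $s_*$, so the contribution of the given type is smooth there too. It is supported in $[s_*,\infty)$, hence flat at $s_*$, and the estimate follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $\ell_\nu(f)=\sum_iP(\nu)f(z_i)=c\ip{X^\bullet,f}$. By Lemma \ref{radial} and the hypothesis, $\ell_\nu(h)=0$ for large $\nu$, hence for all $\nu$. By \eqref{fe}, $\ell_\nu(S(-\nu)h)=0$. Proposition \ref{carlson} and \eqref{Ainv} give
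\[c^2\ip{\delta X^\bullet-Xg^\bullet,BXg^\circ}=0,\qquad g^\bullet=\adj(W)\,c\,\Pi aX^\bullet .\]
The left hand side is a series $\sum e^{-\la\tau}c^2Q_\tau(B)$, so Lemmas \ref{freq} and \ref{types} apply to each $Q_\tau$.

Write the first non-zero term of the series $\delta g^\circ$ as $e^{-\la\tau_0}\nu^{j}(g_*+O(1/\nu))$, with $0\neq g_*\in\mc{Z}^+$. Fix $r,d,t_0$ and take $\tau=r+d+\tau_0$. Point terms have $\beta<1$ and plane terms have $\beta>1$. So the pairs of type $(\{\tanh r,\coth d\},t_0)$ in $Q_\tau$ correspond exactly to the finite set $I$ of triples $(i,C,C')$ with
\[\ip{z_i,v_C}=\sinh r,\qquad d(C,C')=d,\qquad d(\pi_Cz_i,\pi_CC')=t_0 .\]
We have $\ip{z_i,v_{C'}}=\cosh r\sinh d\cosh t_0-\sinh r\cosh d$. Hence fixing $(r,d,t_0)$ is the same as fixing the three inner products, and we must show that $\sum_Ig_*(\pi_{C'}z_i)=0$.

All these pairs are congruent. With $H=H'=1$ their integrals have a common positive value, at least $\nu^{-M}e^{-\nu s_*}$. We divide the estimate of Lemma \ref{types} by $\nu^j$ times this value, and let $\nu\to\infty$. The normalized measures concentrate on the minima of the phase.

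Suppose that $t_0=0$. Then the minima are within distance $t$ of $p=p'$, and $\pi_{C'}\xi_p=\pi_{C'}z_i$. So $\sum_Ig_*(\pi_{C'}z_i)=O(t)$, and we let $t\to0$.

Suppose that $t_0>0$. Then the minimum is unique, given by \eqref{crit} with the plus sign, and we obtain $\sum_Ig_*(\pi_{C'}\xi_{y'})=0$. Let $e$ be the unit tangent vector at $p'=\pi_CC'$ pointing to $\pi_Cz_i$. The span of $p',v_C,e$ meets $C'$ in the geodesic $\sigma(x)=\sqrt{1+x^2}\,\pi_{C'}C+xe$. Taking components along $e$ gives
\[\pi_{C'}\xi_{y'}=\sigma\Big(\frac\mu{\sinh d}\Big),\qquad
\pi_{C'}z_i=\sigma\Big(\frac{\cosh r\sinh t_0}{(1+\ip{z_i,v_{C'}}^2)^{1/2}}\Big).\]
As $t$ varies, the analytic function $\sum_Ig_*(\sigma(x))$ vanishes for uncountably many $x$, hence on $\rr$. The second argument above is the same for all triples in $I$, which concludes the proof.
\end{proof}

\section{Reconstruction of the packing from its projections}

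Let $L$ be a Lorentzian vector space with $1\leq\dim L\leq n+2$, and let $o\in L$ be a unit timelike vector. A \emph{framed packing} over $L$ is a Kleinian packing $\mc{C}$ together with a linear isometric embedding $\iota:L\to\rr^{n+1,1}$ such that $\iota o$ is interior to $N$. Two framed packings are congruent if an isometry matches both the packings and the embeddings. For a $G$-invariant function $h$ on $\mc{C}$, define a locally finite measure on $L$ by
\[\Sigma(\mc{C},\iota;h)=\sum_{C\in\mc{C}}h(C)\,\delta_{\iota^*v_C}.\]

\begin{prop}\label{indep}
Let $(\mc{C}_i,\iota_i)$ be finitely many pairwise non-congruent framed packings over $L$. If $\sum_i\Sigma(\mc{C}_i,\iota_i;h_i)=0$, then all the $h_i$ vanish.
\end{prop}
\begin{proof}
We use descending induction on $\dim L$. Suppose that the claim fails, and discard the indices with $h_i=0$.

Assume first that $\dim L=n+2$. We identify $L$ with $\rr^{n+1,1}$, so that the $\mc{C}_i$ are distinct packings. Choose the index $1$ so that $\Lambda_1$ is maximal for inclusion, and take a $G_1$-orbit on which $h_1\neq0$. Each hyperplane of this orbit belongs to some $\mc{C}_i$ with $i\neq1$. By \eqref{thick}, the normals of the orbit are not contained in finitely many proper subspaces. So it has arbitrarily large finite subsets $\mc{E}$ in which any $n+2$ normals form a basis.

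Fix a large such $\mc{E}$. By the pigeonhole principle, for every $\gamma\in G_1$ there is $i\neq1$ such that $\gamma^{-1}\mc{C}_i$ contains $n+2$ elements of $\mc{E}$. Only finitely many isometric copies of $\mc{C}_i$ contain a given basis, because bases with a given Gram matrix form finitely many $G_i$-orbits. Hence $G_1$ is covered by finitely many cosets of the groups $G_1\cap G_i$, $i\neq1$. By Neumann's lemma \cite{Ne}, one of these groups has finite index in $G_1$. Then $\Lambda_1\subset\Lambda_i$. By maximality $\Lambda_1=\Lambda_i$, so $\mc{C}_1=\mc{C}_i$, a contradiction.

Now let $\dim L<n+2$. Choose a unit timelike $z\in L$ near $o$ such that $\ip{z,\cdot}$ is injective on the countable set of all $\iota_i^*v_C$. Proposition \ref{key}, with $z_i=\iota_iz$, gives
\begin{equation}\label{pairs}
\sum_i\sum_{C\neq C'}g_*(\pi_{C'}z_i)\,\delta_{(\iota_i^*v_C,\ \iota_i^*v_{C'},\ \ip{v_C,v_{C'}})}=0 .
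\end{equation}
Say that $g_*$ is not identically zero on $C_0\in\mc{C}_1$. By \eqref{thick} there is a loxodromic $\gamma\in G_1$ with the following two properties. Its repelling point $\xi_-$ is not on $\partial C_0$ and satisfies $g_*(\pi_{C_0}\xi_-)\neq0$, and its attracting point is not in $\iota_1L$. For large $j$, the hyperplane $C_1=\gamma^jC_0$ then satisfies
\[v_{C_1}\notin\iota_1L,\qquad g_*(\pi_{C_1}z_1)=g_*(\pi_{C_0}\gamma^{-j}z_1)\neq0 .\]

Let $L'=L\oplus\rr v$, where $v$ is a unit spacelike vector whose projection to $L$ is $\iota_1^*v_{C_1}$. Finitely many $(i,C')$ satisfy $\iota_i^*v_{C'}=\iota_1^*v_{C_1}$. For each of them, $v\mapsto v_{C'}$ extends $\iota_i$ to an isometric embedding $\iota_{i,C'}$ of $L'$. Restricted to these $(i,C')$, the identity \eqref{pairs} becomes
\[\sum_{(i,C')}g_*(\pi_{C'}z_i)\big(\Sigma(\mc{C}_i,\iota_{i,C'};1)-\delta_v\big)=0 .\]
The visual measure of a ball from $\iota o$ is a function of $\iota^*v_C$ with values in $(0,1)$, and its sum over a packing is $1$. Integrating this function shows that $\sum g_*(\pi_{C'}z_i)=0$. So the terms $\delta_v$ cancel, and we have a relation over $L'$.

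If $(\mc{C}_i,\iota_{i,C'})$ is congruent to $(\mc{C}_1,\iota_{1,C_1})$, then $i=1$, and the congruence is an element of $G_1$ which fixes $z_1$ and maps $C'$ to $C_1$. All such terms thus have the same non-zero coefficient. After grouping congruent terms the relation is still non-trivial, which contradicts the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sph}]
Take $L=\rr o$ and let $\iota o$ be the centre of the ball model. The cap of $C$ has radius $\theta$ with $\cot\theta=\ip{\iota o,v_C}$. So $\iota o$ is interior to both hulls, and $\Sigma(\mc{C}_1,\iota;1)=\Sigma(\mc{C}_2,\iota;1)$. By Proposition \ref{indep}, an isometry fixing $\iota o$ maps $\mc{C}_1$ to $\mc{C}_2$.
\end{proof}

\section{Euclidean radii}

We now prove Theorem \ref{eucl}. The point of observation is at infinity, so one more step is needed before Proposition \ref{indep} applies.

\begin{proof}[Proof of Theorem \ref{eucl}]
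Let $C_i\in\mc{C}_i$ correspond to the unbounded component. Its sphere has radius $(\sum r_j^n)^{1/n}$. After translations and a common dilation, both $\partial C_i$ are therefore the unit sphere. Let $y_i\in C_i$ be the point with $\xi_{y_i}=\infty$, and put $\ell(f)=f(y_1)-f(y_2)$. Since $X1(y_i)=\zeta_{\Lambda_i}(\la)$, we get from \eqref{split} that $\ell(S(\nu)1)=0$ for all $\nu$. So Proposition \ref{carlson} applies with $h=1$.

For a locally constant $h$, Lemma \ref{radial} gives
\begin{equation}\label{explicit}
[X_dh,\varphi]=(1+\kappa_d)^{n/2}F(\tfrac12+ik,\tfrac12-ik;1+\nu;-\kappa_d)\,\mu_d^h(\varphi).
\end{equation}
Here $\kappa_d=(e^{2d}-1)^{-1}$, and $\mu_d^h(\varphi)$ is the sum of $h(C')\varphi(\pi_CC')$ over the orbits of pairs at distance $d$.

If $n=1$, then $\mc{Z}=0$ and $\delta=g^\circ=1$, and we put $g^\bullet=0$. If $n=2$, then $\mc{Z}$ consists exactly of the locally constant functions. On them $a=1$ and the hypergeometric factor in \eqref{explicit} is $1$. We then put $g^\bullet=\adj(W)\sum_{\varphi\in\mc{Z}}\ell(\varphi)\varphi$. In both cases $\delta,g^\circ,g^\bullet$ are series whose coefficients do not depend on $\nu$. Proposition \ref{carlson} and \eqref{Ainv} give
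\begin{equation}\label{two}
\ell(g^\circ)=0,\qquad c\,\ell(BX\delta g^\circ)-c^2\ip{Xg^\bullet,BXg^\circ}=0 .
\end{equation}
Write $\delta g^\circ=\sum_\tau e^{-\la\tau}h_\tau$. The second identity has the form required by Lemma \ref{freq}, with
\[\Xi_\tau=\sum_k\frac1{\cosh\pi k}\sum_dm_{k,d}\,F(\tfrac12+ik,\tfrac12-ik;1+\nu;-\kappa_d),\]
\[m_{k,d}=(1+\kappa_d)^{n/2}\sum_{\varphi=E_k\varphi}\ell(\varphi)\,\mu_d^{h_{\tau-d}}(\varphi).\]
The sum over $d$ is finite, and the $k$ with $\cosh\pi k=0$ are omitted. To check the hypothesis on $\Xi_\tau$, note that $\Xi_\tau=\nu\int_0^1u^{\nu-1}\Theta(u)du$, where
\[\Theta(u)=\sum_k\frac1{\cosh\pi k}\sum_dm_{k,d}\,\mathsf{P}_{ik-1/2}\big(1+2\kappa_d(1-u)\big)\]
is holomorphic near $[0,1]$ by \eqref{lap}.

Thus $Q_\tau(E_k)=0$ for $k>0$. In $Q_\tau$ the factors $\Phi,H,H'$ are constants, so the integrals \eqref{unfold} of one type are constant multiples of a single positive integral. By Lemma \ref{types} the constants add up to zero. Hence $Q_\tau(M_t)=0$ for all $t$. Spherical functions with distinct parameters are linearly independent, so the finitely many remaining $Q_\tau(E_k)$ vanish too. We conclude that $Q_\tau(B)=0$, and therefore $\Xi_\tau=0$ and $\Theta=0$.

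The vanishing of the Taylor coefficients of $\Theta$ at $u=1$ says that
\[\psi(s)=\sum_k\Upsilon(s,k)\sum_dm_{k,d}\,\kappa_d^s\]
vanishes at all positive integers. By \eqref{ups}, $\Upsilon$ is bounded for $\Re s\geq1$. The relation
\[(s+1)^2\Upsilon(s+1,k)=\big((s+\tfrac12)^2+k^2\big)\Upsilon(s,k)\]
then gives $\Upsilon=O((|s|/k)^{2M})$ for $k\geq2(|s|+M)$ and any $M$. So $\psi(s)(\max_d\kappa_d)^{-s}$ is polynomially bounded in this half-plane, and $\psi=0$ by Carlson's theorem. For $k>0$, the residues of $\psi$ at $s=-\frac12-ik-j$ form a Vandermonde system in the $\kappa_d^{-1}$. Hence $m_{k,d}=0$ for all $k>0$, all $d$ and all $\tau$.

Choose a non-zero coefficient $h=h_{\tau_0}$, and for each $d$ take $\tau=\tau_0+d$. Let $\chi\in C_c^\infty(\rr)$ be even, with spherical transform $\hat\chi$. The spectral expansion of the kernel $\chi(d(y,y'))$ shows that
\[\sum_{i=1,2}(-1)^i\sum_{d(C_i,C')=d}h(C')\,\chi\big(d(y_i,\pi_{C_i}C')\big)\]
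is a fixed finite combination of values $\hat\chi(k)$. The first expression pairs $\chi$ with a discrete measure and the second with an absolutely continuous one, so both vanish.

Let $L$ be the Lorentzian plane with orthonormal basis $(y,v)$, $y$ timelike. Put $\iota_iy=y_i$, $\iota_iv=v_{C_i}$, and $o=y\cosh r+v\sinh r$ with $r>0$ small. The vector $\iota_i^*v_{C'}$ is determined by $d(C_i,C')$ and $d(y_i,\pi_{C_i}C')$. Therefore
\[\Sigma(\mc{C}_1,\iota_1;h)-\Sigma(\mc{C}_2,\iota_2;h)=\ell(h)\,\delta_v,\]
and $\ell(h)=0$ by the first identity in \eqref{two}. By Proposition \ref{indep} the two framed packings are congruent. The congruence is a M\"obius transformation which fixes $\infty$ and preserves the unit sphere, that is, an element of $O(n)$.
\end{proof}

\section{Appendix: the spectral coefficients}

We prove Lemma \ref{coef}. For a point term, Lemma \ref{radial} gives a constant, polynomially bounded in $k$, times
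\[F(\tfrac12+ik,\tfrac12-ik;1+\nu;x)=\nu\int_0^1u^{\nu-1}\,\mathsf{P}_{ik-1/2}\big(1-2x(1-u)\big)\,du,\]
with $x=(1+e^{2r})^{-1}$. The Legendre factor is holomorphic for $|u|<e^{2r}$. Its argument has positive real part for $u$ near $[0,1]$, so \eqref{lap} gives the bound.

Consider now a plane term $X_dh$, with $h$ of parameter $k'$. By the symmetry of $K_d$,
\[[X_dh,\varphi]=c\,a(\nu,k')\ip{h,X_d\varphi}.\]
We unfold, and use ball coordinates on $C$ and $C'$ centred at the feet of the common perpendicular. With $q=e^{-d}$ and $w=|y|^2$, the map $y\mapsto\pi_{C'}\xi_y$ becomes $y\mapsto qy$. So $\ip{h,X_d\varphi}$ is a finite sum of integrals
\begin{equation}\label{ball}
2^n\int_{|y|<1}u^\la(1-w)^{-n}h(y)\,\varphi(qy)\,dy,\qquad u=\frac{1-w}{1-q^2w}.
\end{equation}

An eigenfunction on the ball with parameter $k$ has an expansion
\[(1-w)^s\sum_lF_l(w)H_l(y),\qquad s=\tfrac{n-1}2+ik,\qquad F_l(w)=F(s+l,\tfrac12+ik;\tfrac n2+l;w),\]
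where $H_l$ is a homogeneous harmonic polynomial of degree $l$. As $l\to\infty$, $F_l\to(1-w)^{-1/2-ik}$ locally uniformly in the unit disc. Hence $\|H_l\|_{L^2(S^{n-1})}$ grows subexponentially.

For $h$ we choose the sign of $k'$ as follows. If $h$ is locally constant, take $s=0$; only $F_0=1$ occurs. If $h\in\mc{Z}$, take $\frac12+ik'=-j$ with $j\geq0$ an integer, so that $s=\frac n2-1-j$. Then the $F_l$ are polynomials of degree at most $j$ with bounded coefficients. In both cases the mean of $h(y)\varphi(qy)$ over the sphere $|y|^2=w$ is $(1-w)^s\Theta_0(w)$. The $l$-th term of $\Theta_0$ carries the factor $(qw)^l$, so $\Theta_0$ is holomorphic for $|w|<1/q$.

The involution $w\leftrightarrow u$ preserves the disc of radius $1/q$. Hence \eqref{ball} equals
\[\int_0^1u^{\nu+s-n/2}(1-u)^{n/2-1}\Theta(u)\,du,\]
where $\Theta$ is $\Theta_0(w(u))$ times a fixed function holomorphic in that disc. This is $\mathrm{B}(\nu+s+1-\frac n2,\frac n2)$ times a function \eqref{J}. Moreover
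\[c\,a(\nu,k')\,\mathrm{B}(\nu+s+1-\tfrac n2,\tfrac n2)=\mathrm{const}\cdot\frac{\Gamma(\nu+\frac n2)\Gamma(\nu+1)}{\Gamma(\nu+\frac n2-s)\Gamma(\nu+s+1)},\]
which is rational with real poles both for $s=0$ and for $s=\frac n2-1-j$.

It remains to bound $\Theta_0$ in $k$. The function $\varphi(y)\cosh\big(x\sqrt{(n-1)^2/4+k^2}\big)$ is harmonic on $\hh^n\times\rr_x$, and it is $O(e^{\eta|k|})$ for $|x|<\eta/2$. By analytic elliptic regularity, $\varphi$ extends with this bound to a complex neighbourhood of $\{|y|\leq q\}$ which does not depend on $k$. For $\varrho$ in a fixed complex neighbourhood of $[-1,1]$, the component of degree $l$ of $\theta\mapsto\varphi(q\varrho\theta)$ on $S^{n-1}$ is therefore $O(e^{\eta|k|-\eta'l})$, with $\eta'>0$. Pairing with the expansion of $h$ gives $\Theta_0(\varrho^2)=O(e^{\eta|k|})$ on a smaller neighbourhood. This completes the proof.\qed

\end{document}
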